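\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\subw}{\mathrm{subw}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\title{Submodular Width and Low-Congestion Routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a class $\cH$ of hypergraphs, let $\CSP(\cH)$ be the constraint satisfaction problem restricted to instances whose hypergraph lies in $\cH$. Marx [JACM, 2013] showed that this problem is fixed-parameter tractable when $\cH$ has bounded submodular width. His converse assumes the Exponential Time Hypothesis, and for width $w$ it only rules out exponents $o(w^{1/4})$. We prove that $\CSP(\cH)$ is W[1]-hard for every recursively enumerable class of unbounded submodular width, and we raise $w^{1/4}$ to $w/\log w$, which is within a logarithmic factor of the known algorithms. Both results come from a tight routing theorem: every hypergraph of submodular width $w$ has $\Omega(w/\log w)$ edges that can be joined to a common random vertex by paths of constant expected congestion.
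\end{abstract}

\section{Introduction}

A \emph{hypergraph} $H=(V,E)$ consists of a finite non-empty set $V$ and a family $E$ of non-empty subsets whose union is $V$. Its \emph{primal graph} $G$ has vertex set $V$, and two distinct vertices are adjacent when some edge of $H$ contains both. Paths, neighborhoods, connectivity and tree decompositions always refer to $G$, while the word \emph{edge} refers to a member of $E$. We write $\log$ for the binary logarithm.

A function $b\colon 2^V\to\mathbb{R}_{\ge0}$ is \emph{admissible} if it is monotone and submodular, $b(\emptyset)=0$, and $b(e)\le1$ for all $e\in E$. The \emph{$b$-width} of $H$ is the least $s$ such that some tree decomposition has $b(X)\le s$ for each of its bags $X$. The \emph{submodular width} $\subw(H)$ is the supremum of the $b$-width over all admissible $b$. It is always at least $1$.

An \emph{instance} $\cI$ with hypergraph $H$ has a finite domain $D_v$ for each $v\in V$ and a \emph{constraint} $R_e\subseteq\prod_{v\in e}D_v$ for each $e\in E$. A \emph{solution} is an element of $\prod_{v\in V}D_v$ whose restriction to each edge $e$ lies in $R_e$. Constraints are given as lists of tuples, and $\|\cI\|$ is the length of the input. We also consider the longer \emph{truth table} representation, which has one bit for each element of $\prod_{v\in e}D_v$. An instance is \emph{binary with domain size $D$} if all edges have two vertices and all domains equal $\{1,\dots,D\}$, where $D\ge2$. The problem $\CSP(\cH)$ asks whether an instance whose hypergraph lies in the class $\cH$ has a solution, and $\#\CSP(\cH)$ asks for the number of solutions. Both are parameterized by the hypergraph. In database terms, $\CSP(\cH)$ is the evaluation problem for Boolean conjunctive queries.

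When edges have bounded size, the complexity is governed by treewidth. Grohe~\cite{Gro07} proved that every recursively enumerable class of unbounded treewidth then gives a W[1]-hard problem. Marx~\cite{Mar10} proved that, under the Exponential Time Hypothesis (ETH), the exponent of the running time cannot be $o(\mathrm{tw}/\log\mathrm{tw})$.

For edges of unbounded size, Marx~\cite{Mar13} introduced submodular width and solved instances of width $w$ in time $f(H)\|\cI\|^{O(w)}$. The exponent has since been brought down to essentially $w$~\cite{ANS17,AC26}. He also proved that, under ETH, no recursively enumerable class of unbounded submodular width admits running time $f(H)\|\cI\|^{o(w^{1/4})}$. This falls short of the bounded case in two ways, and to our knowledge both have remained open. Is the problem W[1]-hard whenever the submodular width is unbounded? And must the exponent be nearly linear in $w$?

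Lanzinger~\cite{Lan22} answered the first question for hypergraphs of degree two. Classifications for general hypergraphs, such as~\cite{CGLP20,KR26}, inherit the assumption of ETH. This dependence has become pressing, since a manuscript of October 2026, cited in~\cite{Lan26b}, announces a $2^{o(n)}$ time algorithm for 3-SAT. We have not checked that announcement, and none of our proofs uses it.

We answer both questions in the affirmative.

\begin{theorem}\label{thm:w1}
Let $\cH$ be a recursively enumerable class of hypergraphs of unbounded submodular width. Then $\CSP(\cH)$ is $\mathrm{W}[1]$-hard and $\#\CSP(\cH)$ is $\#\mathrm{W}[1]$-hard, even in the truth table representation.
\end{theorem}

\begin{theorem}\label{thm:exp}
Let $\cH$ be a class of unbounded submodular width, and write $w=\subw(H)$.
\begin{enumerate}
\item Suppose that $\CSP(\cH)$ can be solved in time $f(H)\|\cI\|^{o(w/\log w)}$. Then for every $\varepsilon>0$, binary instances $\cJ$ with $m$ constraints and domain size $D$ can be solved in time $D^{\varepsilon m}\|\cJ\|^{O_\varepsilon(1)}$. In particular, ETH fails.
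\item Suppose that $\CSP(\cH)$ can be solved in time $f(H)\|\cI\|^{o(\sqrt{w/\log w})}$. Then for every $\varepsilon>0$ there is a $k$ such that $k$-cliques in $n$-vertex graphs can be detected in time $O(n^{\varepsilon k})$.
\item There is an absolute constant $c>0$ such that the following holds unconditionally. Fix a hypergraph $H$ with $w$ sufficiently large, and fix a depth. Then there are domains, with truth tables of arbitrarily large total length $\Lambda$, for which every Boolean circuit of that depth and unbounded fan-in that decides solvability has at least $\Lambda^{cw/\log w}$ gates.
\end{enumerate}
\end{theorem}

The structure behind these theorems is the following. A \emph{spider} on a sequence of edges $e_1,\dots,e_h$, with repetitions allowed, is a tuple of paths $Q_1,\dots,Q_h$, called \emph{legs}, such that $Q_i$ starts in $e_i$ and all legs end at the same vertex. A \emph{random spider} is a probability distribution over the spiders on one fixed sequence. Its \emph{congestion} is the maximum, over $e\in E$, of the expected number of legs that meet $e$.

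\begin{theorem}\label{thm:spider}
There is an absolute constant $c>0$ such that every hypergraph of submodular width $w$ has a random spider with at least $cw/\log(2w)$ legs and congestion at most $26$. The order $w/\log w$ is best possible for every constant bound on the congestion.
\end{theorem}

Together with Marx's algorithm, Theorem~\ref{thm:w1} shows that a recursively enumerable class is fixed-parameter tractable exactly when its submodular width is bounded, provided $\mathrm{FPT}\ne\mathrm{W}[1]$. Corollary~\ref{cor:cores} extends this to classes of relational structures, so the parameterized part of Grohe's dichotomy holds for all arities under its original assumption. The same assumption now also replaces the conjecture on binary instances used in~\cite{Mar11} for truth tables. Theorem~\ref{thm:exp}(1) matches the bound known for graphs; we do not remove the logarithmic factor. In related recent work, Lanzinger uses routing to compare submodular width with generalized hypertree width~\cite{Lan26a}, and compares fixed-parameter with polynomial-time tractability~\cite{Lan26b}, in both cases on restricted families.

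\paragraph{Proof Outline.}
Our starting point is the method of Chudnovsky, Codsi, E~S and Lokshtanov~\cite{CCEL26} for coarse tree decompositions, which builds on~\cite{KLSSX24,CEL25}. They consider a linear program in which a separator is paid for by sets from a given family. A cheap solution is rounded to a separator that is downward closed in a layered orientation of the graph. If there is no cheap solution, the dual gives a random path that rarely meets any one set, and many such paths are sampled. We apply this scheme to the family $E$. The rounding and the sampling each lose a factor logarithmic in the size of the graph. We cannot afford that, because $H$ may be arbitrarily large compared with its width.

In Section~\ref{sec:ab} we use downward closed separators to round with only a constant loss. Each vertex is charged its marginal cost given its children, and the charges from all layers telescope inside every edge. Up to the constant, the resulting statement is due to Marx~\cite{Mar13}, as is the cost function $b^*$; we include a short layered proof. In Section~\ref{sec:bal} we combine it with region growing, in the manner of~\cite{LR99,KLSSX24,CCEL26}. This yields a random path, with independent and identically distributed ends, that meets each edge with probability $O(\log w/w)$.

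A hardness reduction also needs places where a whole constraint can be checked, that is, edges that can each send a full unit of flow. Section~\ref{sec:dual} finds them by an extremal argument. We take the random path of least possible load. Discarding a sixth of its distribution cannot reduce the load by much, so we can repeatedly find a heavily used edge and reserve some of the paths through it. Routing from these paths to a random common vertex, as in~\cite{VB81}, gives the spider.

Finally, in Section~\ref{sec:sample} we place the constraints of a binary instance on the edges $e_1,\dots,e_h$. Simulating variables along the paths of a flow goes back to~\cite{Mar10,Mar11,Mar13}. We sample a separate path for every \emph{bit} of every variable. The logarithmic loss of sampling is then a number of extra bits per edge, and so it costs only a polynomial factor in the size of the instance.

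\section{Preliminaries}

We fix a hypergraph $H=(V,E)$ with primal graph $G$, and write $[h]=\{1,\dots,h\}$. A path has a first and a last vertex, which coincide when it has a single vertex. An \emph{$A$--$B$ path} starts in $A$ and ends in $B$, and an \emph{$A$--$B$ separator} is a vertex set that meets all such paths. The sets $A$ and $B$ may intersect. We write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. Two vertex sets are \emph{anticomplete} if no edge meets both.

For $x\colon E\to\mathbb{R}_{\ge0}$ and a vertex set or path $U$, put
\[
|x|=\sum_{e\in E}x_e,\qquad x[U]=\sum_{e\cap U\ne\emptyset}x_e,\qquad x[v]=x[\{v\}].
\]
We call $x$ a \emph{fractional $A$--$B$ separator} if $x[P]\ge1$ for every $A$--$B$ path $P$.

For admissible $b$, let $b(v\mid X)=b(X\cup\{v\})-b(X)$. This number lies in $[0,1]$ and does not increase when $X$ grows. Following Marx~\cite{Mar13}, define
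\[
b^*(Z)=\min_{\prec}\ \sum_{v\in Z}b\bigl(v\mid\{u\in Z\cap N(v):u\prec v\}\bigr),
\]
where $\prec$ ranges over the linear orders of $Z$.

\begin{lemma}\label{lem:star}
For all $Z\subseteq V$ and $v\in V$ we have $b(Z)\le b^*(Z)$ and $b^*(Z\cup\{v\})\le b^*(Z)+1$.
\end{lemma}
\begin{proof}
If each term is conditioned on all earlier vertices, then no term increases and the sum telescopes to $b(Z)$. For the second inequality we may assume $v\notin Z$, and we append $v$ to an optimal order of $Z$.
\end{proof}

\section{Layered Rounding of Fractional $A$--$B$ Separators}\label{sec:ab}

This section is devoted to the following rounding theorem.

\begin{theorem}\label{thm:ab}
Let $b$ be admissible and let $x$ be a fractional $A$--$B$ separator. Then there is an $A$--$B$ separator $S$ with $b^*(S)\le12|x|$.
\end{theorem}

The layers come from the folklore ``one-third trick''. Let $\cD_0$ consist of $\mathbb{R}$ and the intervals $[i2^{-j},(i+1)2^{-j})$ for integers $i$ and $j\ge0$. Let $\cD_1$ consist of their translates by $1/3$. Within either family, two members that intersect are nested.

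\begin{lemma}\label{lem:third}
Every closed interval $I$ of positive length is contained in some $J\in\cD_0\cup\cD_1$ with $|J\cap[0,1]|\le6|I|$.
\end{lemma}
\begin{proof}
If $|I|\ge1/3$, take $J=\mathbb{R}$. Otherwise let $j\ge0$ be the largest integer with $|I|<2^{-j}/3$, so that $2^{-j}\le6|I|$. The sets $2^{-j}\mathbb{Z}$ and $1/3+2^{-j}\mathbb{Z}$ are at distance $2^{-j}/3$, so $I$ avoids one of them. Hence $I$ lies in a member of length $2^{-j}$ of the corresponding family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ab}]
For each vertex $v$ reachable from $A$, let $d_v$ be the minimum of $x[P]$ over all $A$--$v$ paths $P$, and let $I_v=[d_v-x[v],d_v]$. Adjacent vertices $u,v$ satisfy $d_v-x[v]\le d_u$ and $d_u-x[u]\le d_v$, so $I_u\cap I_v\ne\emptyset$. Also $0\in I_v$ for $v\in A$, and $d_v\ge1$ for $v\in B$. Thus the intervals along any $A$--$B$ path cover $[0,1]$.

Let $U$ be the set of reachable vertices with $x[v]>0$. For each $v\in U$ choose $J_v\supseteq I_v$ by Lemma~\ref{lem:third}, and partition $U$ into $U_0,U_1$ so that $J_v\in\cD_i$ for $v\in U_i$. For $r\in[0,1]$ define
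\[
S_r=\{v\in U:r\in J_v\}.
\]
The interval of a reachable vertex outside $U$ is a single point. So $S_r$ is an $A$--$B$ separator for all but finitely many $r$.

Order $U$ by non-increasing length of $J_v$, breaking ties arbitrarily. For $v\in U_i$, let $\mathrm{ch}(v)$ be the set of earlier neighbors of $v$ in $U_i$, which we call its \emph{children}. Put $\mu_v=b(v\mid\mathrm{ch}(v))$.

If $u$ is a child of $v$, then $J_u$ and $J_v$ intersect and belong to the same family, so $J_u\supseteq J_v$. Hence $S_r$ is \emph{downward closed}: with each vertex it contains all children of that vertex. Restricting our order to $S_r$ therefore gives
\begin{equation}\label{eq:closed}
b^*(S_r)\le\sum_{v\in S_r}\mu_v .
\end{equation}

Now let $e\in E$ and $v\in e\cap U_i$. Every earlier vertex of $e\cap U_i$ is a child of $v$, so $\mu_v$ is at most the marginal cost of $v$ given these vertices. Summing over $v$, we get
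\begin{equation}\label{eq:edge}
\sum_{v\in e\cap U_i}\mu_v\le b(e\cap U_i)\le1 .
\end{equation}
Choose $r$ uniformly from $[0,1]$. Since $\PP[v\in S_r]\le6x[v]$, inequalities \eqref{eq:closed} and \eqref{eq:edge} give
\[
\EE\,[b^*(S_r)]\ \le\ 6\sum_{v\in U}x[v]\mu_v\ =\ 6\sum_{e\in E}x_e\sum_{v\in e\cap U}\mu_v\ \le\ 12|x| .
\]
Some $r$ outside the finite exceptional set satisfies $b^*(S_r)\le12|x|$.
\end{proof}

\section{Rounding the Balanced Separator Program}\label{sec:bal}

Let $\pi$ be a probability distribution on $V$. A \emph{$\pi$-flow} is an assignment $\gamma$ of non-negative weights to paths such that, for every ordered pair $(u,v)\in V^2$, the $u$--$v$ paths have total weight at most $\pi(u)\pi(v)$. Its \emph{value} is the total weight of all paths, and it is \emph{full} if its value is $1$. We write $\gamma[e]$ for the total weight of the paths that meet $e$, and we call $\max_e\gamma[e]$ the \emph{load} of $\gamma$.

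Let $\ell$ be the least load of a full $\pi$-flow, taken over all distributions $\pi$. The relevant pairs $(\pi,\gamma)$ form a compact set, which is non-empty because $\pi$ may be a point mass. So the minimum is attained, and $0<\ell\le1$. In this section and the next we set
\[
\tau=\ell/13\qquad\text{and}\qquad K=1/\tau\ge13 .
\]
The \emph{balanced separator program} for $\pi$ has non-negative variables $x_e$ and $y_{u,v}$:
\begin{align}
\text{Minimize:}\quad&\tau|x|+\sum_{u,v\in V}\pi(u)\pi(v)\,y_{u,v}\label{lp}\\
\text{Subject to:}\quad&y_{u,v}+x[P]\ge1\qquad\text{for all $u,v\in V$ and all $u$--$v$ paths $P$.}\nonumber
\end{align}
Its dual asks for the largest value of a $\pi$-flow of load at most $\tau$. Our goal here is the following bound.

\begin{theorem}\label{thm:width}
$\subw(H)=O(K\log K)$.
\end{theorem}

Given a $\pi$-flow $\gamma$ and vertices $u,z$ in the support of $\pi$, let $P_{u,z}$ equal each $u$--$z$ path $P$ with probability $\gamma(P)/(\pi(u)\pi(z))$, and let it be empty with the remaining probability. Let $p_u(e)$ be the probability that $P_{u,z}$ meets $e$ when $z$ is drawn from $\pi$. Then
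\begin{equation}\label{eq:pu}
\sum_u\pi(u)\,p_u(e)=\gamma[e].
\end{equation}
The first lemma says that a flow of large value can be completed at constant cost.

\begin{lemma}\label{lem:complete}
For every $\pi$, every $\pi$-flow of value at least $5/6$ has load greater than $\tau$.
\end{lemma}
\begin{proof}
Let $\gamma$ be such a flow, with load $\lambda$. Call a vertex $u$ in the support of $\pi$ \emph{good} if $P_{u,z}$ is empty with probability at most $1/3$ when $z$ is drawn from $\pi$. The $\pi$-average of this probability is at most $1/6$. By Markov's inequality, the good vertices have measure at least $1/2$. Let $\pi'$ be $\pi$ conditioned on being good, so that $\pi'\le2\pi$.

Fix good vertices $u,v$. Draw $z$ from $\pi$, and then draw $P_{u,z}$ and $P_{v,z}$. With probability at least $1/3$ both are non-empty. Condition on this event and choose a $u$--$v$ path in their union. This path meets an edge $e$ with probability at most $3(p_u(e)+p_v(e))$.

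Drawing $u$ and $v$ independently from $\pi'$ now defines a full $\pi'$-flow. By \eqref{eq:pu}, its load is at most $3(2\lambda+2\lambda)=12\lambda$. Hence $\lambda\ge\ell/12>\tau$.
\end{proof}

\begin{lemma}\label{lem:grow}
For every $\pi$ there are sets $A,B\subseteq V$ with $\pi(A),\pi(B)\ge0.01$ and a fractional $A$--$B$ separator $x'$ with $|x'|=O(K\log K)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:complete} and strong duality, program~\eqref{lp} has a solution $(x,y)$ of value less than $5/6$. In particular $|x|<K$. Let $d(u,v)$ be the minimum of $x[P]$ over all $u$--$v$ paths, or $\infty$ if there is none. This function is symmetric and satisfies the triangle inequality. Moreover, $d(u,v)\le x[U]$ whenever $U$ is connected and contains $u$ and $v$.

Call a set $X$ \emph{narrow} if $d(u,v)\le1/16$ for all $u,v\in X$, including $u=v$. On such a set $y_{u,v}\ge15/16$, so $\frac{15}{16}\pi(X)^2<\frac56$. Thus every narrow set has measure less than $0.95$. Put
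\[
\delta=\tfrac1{160},\qquad t=\lceil70\log(160K+1)\rceil,\qquad\eta=\delta/t,\qquad L=\{v\in V:x[v]<\delta\}.
\]

\begin{claim}\label{cl:clusters}
There are disjoint narrow subsets of $L$, called clusters, that cover all of $L$ except a set of measure at most $0.02$, and such that $d(u,v)\ge\eta$ whenever $u$ and $v$ lie in different clusters.
\end{claim}
\begin{proof}[Proof of the Claim]
Take a maximal family $U_1,\dots,U_p$ of pairwise anticomplete connected sets with $\delta\le x[U_i]<2\delta$, and pick $q_i\in U_i$. No edge meets two of these sets, so $p\le|x|/\delta<160K$.

Call a component $C$ of $G[L]$ \emph{large} if $x[C]\ge\delta$. Let $v$ lie in a large component $C$. Growing a connected set from $v$ inside $C$, one vertex at a time, we reach a set $U$ with $\delta\le x[U]<2\delta$. By maximality, $U\cup U_i$ is connected for some $i$, and then $d(q_i,v)<4\delta$.

Set $L_1=L$ and process $i=1,\dots,p$ in turn. For $0\le j\le t$ let
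\[
X_j=\{v\in L_i:d(q_i,v)\le4\delta+j\eta\},\qquad\phi_j=\pi(X_j)+1/p .
\]
Since $1.01^{70}>2$, we have $\phi_t/\phi_0\le p+1\le1.01^t$. So $\phi_{j+1}\le1.01\,\phi_j$ for some $j<t$. Declare $X_j$ a cluster, discard $X_{j+1}\setminus X_j$, and put $L_{i+1}=L_i\setminus X_{j+1}$.

The new cluster is narrow, because $10\delta=1/16$. By the triangle inequality, its distance from $L_{i+1}$ is at least $\eta$. The measure discarded in this step is at most $0.01(\pi(X_j)+1/p)$. As the clusters are disjoint, the total discarded measure is at most $0.02$.

The final set $L_{p+1}$ contains no vertex of a large component. For every other component $C$ of $G[L]$, declare $C\cap L_{p+1}$ a cluster. It is narrow because $x[C]<\delta$. A path between two such clusters contains a vertex outside $L$, so their distance is at least $\delta\ge\eta$.
\end{proof}

Start with $A=V\setminus L$, and add clusters to $A$ one at a time as long as $\pi(A)<0.01$. Let $B$ be the union of $V\setminus L$ and the unused clusters. By Claim~\ref{cl:clusters} we have $\pi(A\cup B)\ge0.98$, so the process ends with $\pi(A)\ge0.01$. If no cluster was added, then $B\supseteq A$. Otherwise $\pi(A)<0.96$, and so $\pi(B)\ge0.02$.

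Every $A$--$B$ path $P$ has an end outside $L$ or joins two different clusters. In both cases $x[P]\ge\eta$. Thus $x'=x/\eta$ is a fractional $A$--$B$ separator, and $|x'|<160Kt$.
\end{proof}

The last lemma is the usual construction of a tree decomposition from balanced separators, in the form that Marx~\cite{Mar13} gave it for $b^*$.

\begin{lemma}\label{lem:rec}
Let $b$ be admissible and $s\ge0$. Suppose that for every $\pi$ there is a set $S$ with $b^*(S)\le s$ such that all components of $G-S$ have measure at most $0.99$. Then the $b$-width of $H$ is at most $101(s+1)$.
\end{lemma}
\begin{proof}
Put $M=100(s+1)$. We prove the following by induction on $|C|$. If $C$ is a non-empty connected set and some $Z\supseteq N(C)$ has $b^*(Z)\le M$, then $G[N[C]]$ has a rooted tree decomposition whose root bag contains $N(C)$ and whose bags $X$ all satisfy $b(X)\le101(s+1)$. Applying this to each component of $G$ with $Z=\emptyset$ proves the lemma.

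Fix an optimal order of $Z$. Let $\mu(v)$ be the term of $v$ in $b^*(Z)$, and let $\mu$ vanish outside $Z$. Apply the hypothesis to the normalization of $\mu$, or to any distribution if $\mu=0$, and add one vertex of $C$ to the resulting set. By Lemma~\ref{lem:star} we obtain a set $S$ that meets $C$ and has $b^*(S)\le s+1$, such that $\mu(W)\le0.99M$ for every component $W$ of $G-S$. Take $N(C)\cup(S\cap C)$ as the root bag. Its $b$-value is at most $b(Z)+b(S)\le101(s+1)$.

Let $C'$ be a component of $G[C\setminus S]$, let $W$ be the component of $G-S$ that contains it, and put $Z'=S\cup(Z\cap W)$. A vertex of $N(C')\setminus S$ lies in $W$ and in $N(C)$, so $N(C')\subseteq Z'$.

Order $Z'$ by listing $S$ in an optimal order and then $Z\cap W$ in the order of $Z$. All neighbors of a vertex $v\in Z\cap W$ lie in $W\cup S$. So each earlier neighbor of $v$ in $Z$ is also an earlier neighbor of $v$ in $Z'$, and the term of $v$ is at most $\mu(v)$. Therefore
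\[
b^*(Z')\le s+1+0.99M=M .
\]
Since $|C'|<|C|$, induction gives a decomposition of $G[N[C']]$. The set $N(C')$ lies in our root bag, so attaching all these decompositions to the root completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $b$ be admissible and let $\pi$ be a distribution. Lemma~\ref{lem:grow} and Theorem~\ref{thm:ab} give sets $A,B$ of measure at least $0.01$ and an $A$--$B$ separator $S$ with $b^*(S)=O(K\log K)$. Each component of $G-S$ misses $A$ or misses $B$, so it has measure at most $0.99$. By Lemma~\ref{lem:rec} the $b$-width is $O(K\log K)$, with an absolute implied constant.
\end{proof}

\section{From the Dual Program to Random Spiders}\label{sec:dual}

Here we prove Theorem~\ref{thm:spider}. Its two assertions correspond to the next two lemmas.

\begin{lemma}\label{lem:peel}
$H$ has a random spider with more than $K/6$ legs and congestion at most $26$.
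\end{lemma}
\begin{proof}
Choose $\pi$ and a full $\pi$-flow $\gamma$ of load $\ell=13\tau$. We construct edges $e_i$ and flows $\gamma_i$ of value $\tau$, such that $\sum_i\gamma_i\le\gamma$ and every path in the support of $\gamma_i$ meets $e_i$.

Suppose that $\gamma_1,\dots,\gamma_{i-1}$ have been chosen and that $(i-1)\tau\le1/6$. The remainder $\gamma'=\gamma-\sum_{j<i}\gamma_j$ is a $\pi$-flow of value at least $5/6$. By Lemma~\ref{lem:complete}, some edge $e_i$ has $\gamma'[e_i]>\tau$. Restrict $\gamma'$ to the paths that meet $e_i$ and scale it down to value $\tau$; this is $\gamma_i$. The process stops after $h>1/(6\tau)=K/6$ steps.

The spider on $e_1,\dots,e_h$ is sampled as follows. Draw $z$ from $\pi$. For each $i\in[h]$, independently of $z$, draw a path $P_i$ from the distribution $\gamma_i/\tau$, and let $u_i$ be its first vertex. Then draw $P_i'$ with the law of $P_{u_i,z}$ for the flow $\gamma$. It is never empty, because $\gamma$ is full. The union of $P_i$ and $P_i'$ is connected, meets $e_i$ and contains $z$. Let $Q_i$ be an $e_i$--$z$ path in this union.

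Fix $e\in E$. From $\sum_i\gamma_i\le\gamma$ we get
\[
\sum_{i}\PP[P_i\text{ meets }e]\le\frac{\gamma[e]}{\tau}\le13
\qquad\text{and}\qquad
\sum_{i}\PP[u_i=u]\le\frac{\pi(u)}{\tau}\quad\text{for all }u .
\]
The second bound and \eqref{eq:pu} give
\[
\sum_{i}\PP[P_i'\text{ meets }e]=\sum_u\sum_i\PP[u_i=u]\,p_u(e)\le\frac{\gamma[e]}{\tau}\le13 .
\]
Hence the congestion is at most $26$.
\end{proof}

\begin{lemma}\label{lem:tight}
Let $H$ be a cubic graph on $n$ vertices that has a random spider with $h$ legs and congestion at most $a$. Then $h\log(h/(18a))\le2an$.
\end{lemma}
\begin{proof}
We may assume that $\rho=\log(h/(18a))$ is positive. Since $Q_i$ always meets $e_i$, no edge occurs more than $a$ times among $e_1,\dots,e_h$. A ball of radius $\rho$ has at most $3\cdot2^\rho$ vertices, so it meets $e_i$ for at most $9a2^\rho=h/2$ indices $i$. Thus in every spider at least $h/2$ legs have more than $\rho$ vertices. On the other hand, each vertex lies on at most $a$ legs in expectation. So $h\rho/2\le an$.
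\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spider}]
By Theorem~\ref{thm:width}, either $K\ge w$ or $w=O(K\log w)$. In both cases Lemma~\ref{lem:peel} gives the required spider.

For tightness, take a cubic expander on $n$ vertices. Its treewidth is $\Omega(n)$; see~\cite{GM09}. The function $b(X)=|X|/2$ is admissible, so its submodular width is $w=\Theta(n)$. By Lemma~\ref{lem:tight}, a random spider of constant congestion has $O(w/\log w)$ legs.
\end{proof}

\section{Sampling an Instance from a Spider}\label{sec:sample}

Let $h(H)$ be the largest number of legs of a random spider of congestion at most $26$ in $H$. No edge occurs more than $26$ times in the sequence of such a spider, so $h(H)\le26|E|$. For a fixed sequence, the existence of a suitable distribution is a finite system of linear inequalities with integer coefficients. Hence $h(H)$, and a random spider with rational probabilities that attains it, can be computed from $H$.

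\begin{theorem}\label{thm:sim}
There are a computable function $f$ and a deterministic algorithm with the following behavior. The input is a hypergraph $H$ and a binary instance $\cJ$ with $m$ constraints and domain size $D$. Put $g=\lceil m/h(H)\rceil$. In time $f(H)(\|\cJ\|D^g)^{O(1)}$, the algorithm outputs the truth tables of an instance $\cI$ with hypergraph $H$ such that:
\begin{enumerate}
\item $\cI$ and $\cJ$ have the same number of solutions.
\item The truth tables of $\cI$ have total length at most $|E|\cdot D^{1000g}$.
\item Once $H$, $D$ and the hypergraph of $\cJ$ are fixed, the domains of $\cI$ are fixed, and each table entry of $\cI$ is a constant or a fixed conjunction of table entries of $\cJ$.
\end{enumerate}
\end{theorem}
\begin{proof}
Compute a random spider of congestion at most $26$ on $e_1,\dots,e_h$, where $h=h(H)$. Put $a_i(e)=\PP[Q_i\text{ meets }e]$, so that $\sum_ia_i(e)\le26$. Split the constraints of $\cJ$ into $h$ groups of size at most $g$, some possibly empty. Let $Y_i$ be the set of variables (vertices of $\cJ$) that occur in group $i$, so that $|Y_i|\le2g$. Encode domain elements by distinct strings of $\beta=\lceil\log D\rceil$ bits. A \emph{label} is a pair $(y,s)$, where $y$ is a variable and $s\in[\beta]$.

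\smallskip\noindent\emph{Routing.}
Consider a label $(y,s)$, and let $i_1,\dots,i_p$ be the indices $i$ with $y\in Y_i$. Create the $p$ \emph{requests} $(i_1,i_2),\dots,(i_{p-1},i_p),(i_p,i_1)$, each carrying this label. Over all labels, an index $i$ occurs at most $2\beta|Y_i|\le4g\beta$ times as an end of a request.

For each request $(i,j)$ independently, sample a spider and choose a shortest $e_i$--$e_j$ path in $G[V(Q_i)\cup V(Q_j)]$. Call it the \emph{route} of the request. A route is an induced path of $G$, so it has at most two vertices in any edge. It meets $e$ with probability at most $a_i(e)+a_j(e)$.

Let $\chi_e$ be the number of routes that meet $e$. It is a sum of independent Bernoulli variables, and $\EE[\chi_e]\le26\cdot4g\beta=104g\beta$. A Bernoulli variable $\xi$ of mean $\theta$ has $\EE[4^\xi]=1+3\theta\le\exp(3\theta)$. Since $\beta\le2\log D$, we obtain
\begin{equation}\label{eq:size}
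\EE\Bigl[\sum_{e\in E}4^{\chi_e}\Bigr]\le|E|\exp(312g\beta)\le|E|\cdot D^{1000g}.
\end{equation}

We fix the routes one at a time by the method of conditional expectations~\cite{Rag88}. Each conditional expectation is a sum of $|E|$ products, with one rational factor per request. The sizes of these factors, and the number of choices for each route, are bounded in terms of $H$. So within the stated time we find routes for which $\sum_e4^{\chi_e}$ obeys the bound in \eqref{eq:size}.

\smallskip\noindent\emph{The instance.}
A vertex $v\in V$ stores one bit for each route through $v$, and this bit carries the label of the request. The domain $D_v$ is the set of all assignments to these bits; it has one element if there are none. An assignment to the vertices of an edge $e$ belongs to $R_e$ when both of the following hold.
\begin{itemize}
\item Any two bits stored in $e$ that carry the same label are equal.
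\item For every $i$ with $e_i=e$, the bits stored in $e$ encode domain elements for the variables in $Y_i$, and these elements satisfy all constraints of group $i$.
\end{itemize}
The second condition is meaningful, because each label of a variable in $Y_i$ has a route that starts in $e_i$. At most $2\chi_e$ bits are stored in $e$, so its truth table has length at most $4^{\chi_e}$. This gives (2) and the running time. The routes do not depend on the relations of $\cJ$, which gives (3).

For (1), note that consecutive vertices of a route share an edge, and that consecutive routes of one label meet a common edge $e_i$. So in a solution of $\cI$, all bits with the same label agree. They define one value for each variable of $\cJ$, and these values satisfy every group. Conversely, writing the bits of a solution of $\cJ$ along the routes gives a solution of $\cI$. These two maps are inverse to each other.
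\end{proof}

\section{Proof of Theorem~\ref{thm:w1}}

We reduce from the clique problem.

\begin{proposition}[\cite{DF95,FG04}]\label{prop:clique}
With parameter $k$, deciding whether a graph has a clique on $k$ vertices is $\mathrm{W}[1]$-hard, and counting such cliques is $\#\mathrm{W}[1]$-hard.
\end{proposition}

Let $F$ be a graph with vertex set $[n]$, where $n\ge2$, and let $k\ge2$. Define $\cJ(F,k)$ to be the binary instance with variables $y_1,\dots,y_k$ and domain size $n$ which requires, for all $i<j$, that $y_i<y_j$ and that $y_i$ and $y_j$ are adjacent in $F$. It has $\binom k2$ constraints, and its solutions correspond bijectively to the $k$-cliques of $F$.

\begin{proof}[Proof of Theorem~\ref{thm:w1}]
Given $(F,k)$, enumerate $\cH$ until a hypergraph $H$ with $h(H)\ge\binom k2$ appears. One exists by Theorem~\ref{thm:spider}, and the time spent is a computable function of $k$. Apply Theorem~\ref{thm:sim} to $H$ and $\cJ(F,k)$. Here $g=1$, so the total time is $f'(k)n^{O(1)}$, with $f'$ computable and an absolute constant in the exponent. The output has hypergraph $H$, which depends only on $k$, and it has exactly as many solutions as $F$ has $k$-cliques. Truth tables can be converted to lists in polynomial time. The theorem follows from Proposition~\ref{prop:clique}.
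\end{proof}

The same reduction applies to finite relational structures, which we take to have positive arities and at least one tuple. The \emph{core} of $\mathbf A$ is a smallest substructure to which $\mathbf A$ has a homomorphism. Every endomorphism of a core is an automorphism, and each of its elements occurs in a tuple. The hypergraph of a core has one edge for each tuple, consisting of the entries of that tuple. The dichotomy below was proved under ETH in~\cite{CGLP20}, and the passage to cores is the standard one used there and in~\cite{Gro07}.

\begin{corollary}\label{cor:cores}
Let $\mathcal A$ be a recursively enumerable class of structures, with no bound on the arities. Consider the problem of deciding whether $\mathbf A\in\mathcal A$ has a homomorphism to a given structure $\mathbf B$, parameterized by $\mathbf A$. It is fixed-parameter tractable if the cores of the members of $\mathcal A$ have bounded submodular width, and it is $\mathrm W[1]$-hard otherwise.
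\end{corollary}
\begin{proof}
In the first case, compute the core by brute force and apply the algorithm of~\cite{Mar13}.

In the second case, given $(F,k)$, find $\mathbf A\in\mathcal A$ whose core $\mathbf C$ has a hypergraph $H$ with $h(H)\ge\binom k2$. Construct $\cI$ as above. The universe of $\mathbf B$ is $\{(v,a):v\in V,\ a\in D_v\}$. For each tuple $(v_1,\dots,v_r)$ in a relation of $\mathbf C$ and each $\sigma\in R_{\{v_1,\dots,v_r\}}$, put $((v_1,\sigma(v_1)),\dots,(v_r,\sigma(v_r)))$ in the corresponding relation of $\mathbf B$.

The solutions $\sigma$ of $\cI$ correspond exactly to the homomorphisms from $\mathbf C$ to $\mathbf B$ of the form $v\mapsto(v,\sigma(v))$. If $\varphi$ is any homomorphism from $\mathbf C$ to $\mathbf B$, then its first coordinate is an endomorphism of $\mathbf C$, hence an automorphism $\alpha$, and $\varphi\circ\alpha^{-1}$ has that form. So $\mathbf C$, and equivalently $\mathbf A$, maps to $\mathbf B$ if and only if $F$ has a $k$-clique.
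\end{proof}

\section{Proof of Theorem~\ref{thm:exp}}

Two known results are needed. The second is the lower bound of Li, Razborov and Rossman for colored subgraph isomorphism, in the case where the pattern is a cubic expander.

\begin{proposition}[\cite{IPZ01}]\label{prop:ipz}
If for every $\varepsilon>0$ the $3$-colorability of graphs with $m$ edges can be decided in time $2^{\varepsilon m}$ times a polynomial, then ETH fails.
\end{proposition}

\begin{proposition}[\cite{LRR17}]\label{prop:lrr}
There is $c_0>0$ such that, for every sufficiently large $m$, some graph $F$ with at most $m$ edges and no isolated vertices has the following property. For every fixed depth there are infinitely many $D$ such that circuits of that depth and unbounded fan-in need at least $D^{c_0m}$ gates to decide, from the truth tables, the binary instances with hypergraph $F$ and domain size $D$.
\end{proposition}

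\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Fix $H$ and write $h=h(H)$. By Theorem~\ref{thm:spider}, $h=\Omega(w/\log w)$. Suppose that instances with hypergraph $H$ can be solved in time $O(\|\cI\|^\kappa)$, where $\kappa\ge1$. By Theorem~\ref{thm:sim}, a binary instance $\cJ$ with $m$ constraints and domain size $D$ can then be solved in time
\begin{equation}\label{eq:time}
O_H\bigl(\|\cJ\|^{C}\cdot D^{C\kappa\lceil m/h\rceil}\bigr),
\end{equation}
where $C$ is an absolute constant.

For (1), the hypothesis lets us choose $H\in\cH$ with $C\kappa\le\varepsilon h$. The exponent of $D$ in \eqref{eq:time} is then at most $\varepsilon m+C\kappa$. Since $D\le\|\cJ\|$, this is the stated running time. The case $D=3$ includes $3$-colorability, so ETH fails by Proposition~\ref{prop:ipz}.

For (2), put $k=\lfloor\sqrt h\rfloor=\Omega(\sqrt{w/\log w})$, so that $\binom k2\le h$. Applying \eqref{eq:time} to $\cJ(F,k)$ detects $k$-cliques in time $O_H(n^{C'\kappa})$, for an absolute constant $C'$. By the hypothesis we can choose $H\in\cH$ with $C'\kappa\le\varepsilon k$.

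For (3), take $F$ from Proposition~\ref{prop:lrr} with $m=h$. Apply Theorem~\ref{thm:sim} to the instances with hypergraph $F$ and domain size $D\ge|E|$. Here $g=1$, and some edge of $H$ stores all bits of two variables, so $D^2\le\Lambda\le D^{1001}$. By part (3) of that theorem, a circuit for the resulting instances on $H$ becomes a circuit for the instances on $F$ after adding one layer of at most $\Lambda$ gates. Hence, for infinitely many $D$, the former circuit has at least $D^{c_0h}-\Lambda$ gates. When $w$, and therefore $h$, is large enough, this is at least
\[
D^{c_0h/2}\ \ge\ \Lambda^{c_0h/2002}\ =\ \Lambda^{\Omega(w/\log w)} .\qedhere
\]
\end{proof}

\end{document}
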